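\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}

\begin{document}

\title{Extended states in networks of random unitary matrices, in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Place an independent Haar unitary scattering matrix at every vertex of $\Z^d$, and join neighbouring vertices by $n$ channels in each direction. For $d\ge3$ and every fixed, sufficiently large $n$, we prove that the resulting unitary operator almost surely has purely absolutely continuous spectrum. The main estimate bounds the return probability, which is a sum of polynomial unitary group integrals of all degrees.
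\end{abstract}

\section{Introduction}

\subsection{Background}

Polynomial integrals over the unitary group $\U(N)$ reduce to Weingarten functions \cite{Wei,Col}. Using truncations of unitary matrices, Novaes \cite{Nov} expanded these functions as sums over maps, which were suggested by the correlated trajectories of a wave in one chaotic cavity. We study an infinite medium built from such cavities.

Let every oriented edge of $\Z^d$ carry $n$ channels, and put $N=2dn$. At each vertex $v$, a matrix $V_v\in\U(N)$ sends the incoming channels to the outgoing ones. Together these matrices define a unitary operator $V$ on square-summable functions of the channel. The evolution operator is
\[ U=ZV, \]
where $Z={\rm diag}(z_a)$ consists of independent uniform phases, independent of $V$. If the $V_v$ are Haar distributed, $U$ and $V$ have the same law. This is a network model in the sense of Shapiro and of Chalker and Coddington \cite{Sha,CC}; see also \cite{Tan}. It is a unitary counterpart of Wegner's $n$-orbital model \cite{Weg}.

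Fix a channel $a$ and let $\Pi$ be the projection that deletes it. The mean probability of ever returning to $a$ is
\be\label{ret} \mathcal{R}=\sum_{t\ge1}\E|c_t|^2,\qquad c_t=\langle\delta_a,U(\Pi U)^{t-1}\delta_a\rangle. \ee
In the Haar case each term is a polynomial integral over a product of unitary groups. Its leading order in $1/N$ is given by a classical random walk, and for $d\ge3$ these leading terms add up to $O(1/N)$. This does not bound $\mathcal R$, because the degree is unbounded and the expansion of a Weingarten function diverges once the degree exceeds $N$. Anderson localization would give $\mathcal R=1$. Scaling theory \cite{AALR} predicts that it does not occur for $d\ge3$ and large $n$. This prediction is the extended states conjecture for the model.

Localization has been proved for unitary models close to a decoupled limit \cite{HJS,ABJ}. On the metallic side, the closest results concern Hermitian or effective models. They include extended states on trees \cite{Kle}, bulk universality on random regular graphs \cite{HHW}, diffusion on time scales tied to the disorder strength \cite{ESY}, and a quasi-diffusive phase of a supersymmetric sigma model on $\Z^3$ \cite{DSZ}. Band matrices in $d\ge3$ are delocalized when the band width is at least a power of the system size \cite{DYYY}. We also recall, without having verified it, a 2026 announcement by OpenAI of absolutely continuous spectrum for the weakly disordered Hermitian Anderson model in $d\ge3$. Nothing below uses it. We know of no earlier proof of extended states for the present networks at fixed $n$.

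\subsection{Results and discussion}

Call a matrix in $\U(N)$ \emph{flat} if the squared moduli of its entries are at most $N^{-1/2}$, and the matrix of these squared moduli has norm at most $3/4$ on vectors of sum zero. We assume that the $V_v$ are independent and identically distributed, almost surely have no zero entry, and are flat with probability at least $1-\exp(-N^{1/4})$. This holds for Haar matrices when $N$ is large (see the Appendix). It also holds for the deterministic Fourier matrix, in which case the phases are the only disorder.

\medskip
{\bf Theorem 1} \emph{For every $d\ge3$ there is $n_0$ such that, for all $n\ge n_0$ and every channel,}
\[ \mathcal R\le 2N^{-1/20}. \]

{\bf Theorem 2} \emph{For $d\ge3$ and $n\ge n_0$, the spectrum of $U$ is almost surely purely absolutely continuous and fills the unit circle.}
\medskip

The number of channels stays fixed while the volume is infinite. We have not optimized the constants. We do not prove a diffusion law, and we do not treat time-reversal symmetric cavities.

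The proof starts with every channel cut open and reconnects the channels one at a time. On average, reconnecting one channel acts on the transition probabilities exactly as eliminating a node acts on a classical network. Unitarity makes the fluctuation small relative to the Dirichlet form of that network. This controls very large finite volumes (Section 3). An induction on scales then handles the rare regions where the estimates fail, by treating them as perturbations of small rank (Section 4).

Several ideas come from elsewhere. Exact averaging by analyticity goes back to Lloyd \cite{Llo}, and the reduction of a unitary matrix by one channel is studied by Neretin \cite{Ner}. Martingale flows of resolvents appear in \cite{vSW,DYYY}. Kyng and Sachdeva \cite{KS} analysed elimination in random order by matrix martingales, for graph Laplacians. The induction follows the pattern of Fr\"ohlich and Spencer \cite{FS}. The link between return probabilities and spectral measures is in \cite{GVWW}, and our proof of purity adapts an idea of Jak\v{s}i\'c and Last \cite{JL}.

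\subsection{Connection with physics}

A Haar matrix is the standard model of a chaotic cavity without time-reversal symmetry \cite{BS}, so our network describes a granular metal. Diagrammatic expansions \cite{BB,Nov} give the interference corrections to classical transport order by order. Theorem 2 shows that, in three dimensions, these corrections do not add up to an insulator. The open channels in the proof play the role of B\"uttiker's voltage probes \cite{But}, and removing them lets the coherence length grow to infinity.

\section{Basic concepts}

\subsection{Truncations}

Number the channels leaving $v$ by $0,\dots,N-1$, and place the $i$th at $(Nv_1+i,v_2,\dots,v_d)$. The channels become the \emph{sites} of $\Z^d$, and $V_{ab}=0$ for $|a-b|>2N$. Distances are in the maximum norm, and $B(a,r)$ is the corresponding ball. We ignore rounding of large lengths. The norm $\|\cdot\|$ is the Euclidean or operator norm. Constants $C,c>0$ depend only on $d$.

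Let $X$ be a finite set of sites, called \emph{closed}; all other sites are \emph{open}. With $Z_X=Z1_X$, put
\[ G_X=(V^*-Z_X)^{-1}. \]
This is the sum over paths whose intermediate sites lie in $X$. It exists almost surely, since $\det(1-Z_XV_{XX})$ is a nonzero polynomial in the phases. We have
\be\label{res} G_{X'}-G_X=G_X(Z_{X'}-Z_X)G_{X'}=G_{X'}(Z_{X'}-Z_X)G_X, \ee
and, for $G=G_X$ and a finite set $J$ of open sites,
\be\label{close} G_{X\cup J}=G+G_{\cdot J}(Z_J^{-1}-G_{JJ})^{-1}G_{J\cdot}. \ee

The \emph{scattering matrix} $S_X$ is the restriction of $G_X$ to the open sites, extended by the identity on $X$. Its rows and columns have finite support. We write $S^J$ for the result of closing $J$ in a scattering matrix $S$; the rank of $S^J-S$ is at most $3|J|$. Closing one site $l$ gives
\be\label{one} S'_{ab}=S_{ab}+S_{al}wS_{lb}\quad(a,b\ne l),\qquad w=\frac{z_l}{1-z_lS_{ll}}. \ee
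If $|S_{ll}|<1$, then $\E w=\E w^2=0$ and $\E|w|^2=(1-|S_{ll}|^2)^{-1}$.

By conservation of flux, $S^J$ is unitary, and it is a contraction when the $z_l$ lie in the unit disk. Its entries are therefore bounded holomorphic functions on the polydisk. In particular, the average of $S^J_{ab}$ over $Z_J$ is $S_{ab}$, for $a,b\notin J$.

\subsection{Dirichlet forms}

The matrix $P_{ab}=|S_{ab}|^2$ is doubly stochastic. For real $f$ of finite support, set
\be\label{form} \cE(f)=\langle f,(1-P)f\rangle=\frac12\sum_{a,b}P_{ab}(f_a-f_b)^2=\frac12\|[S,f]\|_{\rm HS}^2. \ee
Given a finite set $K$ of open sites, we regard $\cE$ as a symmetric matrix on $\R^K$, functions being zero outside $K$. For $K'\subset K$, the inverse of $(\cE^{-1})_{K'K'}$ is the form obtained by minimizing $\cE$ over extensions from $K'$ to $K$.

We call $(S,K)$ \emph{$(q,m)$-conducting} if $P_{ab}\le m$ for distinct $a,b\in K$, the matrix $\cE$ is invertible, and
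\be\label{cond} \langle u,\cE^{-1}u\rangle\le(1+q)\|u\|^2+m^2\|u\|_1^2\qquad(u\in\R^K). \ee
This property passes to subsets of $K$. For $u,f\in\R^K$ and weights $p_a\ge0$, inequality (\ref{cond}) implies
\begin{align}
\langle u,Pu\rangle&\le q\|u\|^2+m^2\|u\|_1^2,\label{small}\\
\sum_ap_af_a^2&\le\Big((1+q)\max_ap_a+m^2\sum_ap_a\Big)\cE(f).\label{hardy}
\end{align}
The first follows from $\cE+\cE^{-1}\ge2$, and gives $P_{aa}\le q+m^2$. The second follows by bounding the norm of $p^{1/2}\cE^{-1}p^{1/2}$.

We use the Sobolev inequality $\|F\|^2_{2d/(d-2)}\le C\|\nabla F\|^2$ for finitely supported functions on $\Z^d$, $d\ge3$. We also use Varopoulos' theorem \cite{Var}: if the Dirichlet form of a symmetric sub-Markov semigroup satisfies $\|f\|^2_{2d/(d-2)}\le A\,\cE(f)$, then $e^{-t\cE}(a,b)\le C(A/t)^{d/2}$.

\subsection{Probability estimates}

Throughout, $\lambda$ is a large parameter. We use the matrix Freedman inequality \cite{Tro} in the following form. Let $W_i$ be martingale differences of dimension at most $e^\lambda$, with $\|W_i\|\le\alpha$. Outside an event of probability $e^{-5\lambda}$, a partial sum has norm at most $C\lambda\alpha$ whenever the corresponding sums of conditional expectations of $W_iW_i^*$ and $W_i^*W_i$ have norm at most $\alpha^2$.

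For a fixed finite contraction $T$ and vectors of norm at most one,
\be\label{weak} \Prob\big(|\langle u,(Z^{-1}-T)^{-1}v\rangle|>t\big)\le C/t. \ee
To see this, multiply $Z$ by one more uniform phase $\zeta$ and condition on $Z$. The function $\langle u,(1-\zeta ZT)^{-1}u\rangle$ has nonnegative real part for $|\zeta|<1$ and equals $\|u\|^2$ at zero. Kolmogorov's weak type inequality and polarization give (\ref{weak}).

If $\psi$ is a unit vector supported in $X$, and $\delta\le1$, then
\be\label{quasi} \|\psi-1_XT\psi\|\le\delta\quad\Longrightarrow\quad\|\psi-T\psi\|\le3\sqrt\delta, \ee
because $\|1_{X^c}T\psi\|^2\le1-(1-\delta)^2$. Apply (\ref{weak}) to all entries of $(Z_\Omega^{-1}-V_{\Omega\Omega})^{-1}$, and then use (\ref{quasi}). For a finite set $\Omega$, outside an event of probability $C|\Omega|^3e^{-\lambda}$, we get
\be\label{weg} \|G_X\|\le e^{3\lambda}\quad\text{for all }X\subset\Omega\text{ simultaneously}. \ee

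Together with (\ref{res}), this gives a \emph{comparison principle}. Suppose $X,X'\subset\Omega$ agree on $B(a,r)$, and row $a$ of $G_X$ has norm at most $\delta$ outside that ball. Then the rows of $G_X$ and $G_{X'}$ at $a$ differ by at most $e^{3\lambda}\delta$. The same holds for columns and, up to a constant factor, for the scattering matrices.

\section{Finite networks}

In this section $S$ is fixed, and only the phases of the sites being closed are random.

\subsection{Closing channels}

{\bf Lemma 1} \emph{Let $(S,K)$ be $(q,m)$-conducting, with $q\le1/100$, $|K|\le e^\lambda$ and $m\le\lambda^{-1000}$. Let $J\subset K$, $K'=K\setminus J$ and $S'=S^J$. With probability at least $1-e^{-\lambda}$:}
\begin{itemize}
\item[(i)] \emph{the form of $S'$ on $K'$ satisfies $\cE'^{-1}\le(1+m^{1/3})(\cE^{-1})_{K'K'}$;}
\item[(ii)] \emph{$|S'_{ab}-S_{ab}|^2\le\lambda^5m$ for all $a,b\in K'$;}
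\item[(iii)] \emph{if every row and column of $P_{KK}$ has mass at most $m^2$ at distances greater than $R$, then $|S'_{ab}|^2\le m^{1.04}$ for $a,b\in K'$ with $|a-b|\ge R/m$.}
\end{itemize}

\emph{Proof.} Close the sites of $J$ in uniformly random order. Let $k$ be the number not yet closed. Symbols denote current objects, and a subscript $0$ denotes initial ones, so $k_0=|J|$. Expectations are conditional on the past. On the current set $K$, put
\[ A=1-P,\qquad H=A^{-1},\qquad\Gamma=\tfrac12(H+H^T)=H\cE H^T=H^T\cE H. \]

Let $\mu=\lambda^6m$. Stop if an off-diagonal entry of $P_{KK}$ exceeds $\mu$, if (i) fails for the current set, or if $\Gamma\le2(\Gamma_0)_{KK}$ fails. Before stopping, (\ref{cond})--(\ref{hardy}) hold with $q$ replaced by $1/50$ and $m^2$ by $2m^2$. Thus $P_{ll}\le1/40$ and $|w|\le2$. The estimates below hold up to and including the stopping time, and show that stopping does not occur. They use Freedman's inequality at most $Ce^{2\lambda}$ times. Note that $\sum_k1/k\le2\lambda$.

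\emph{The Dirichlet form.} Let $l$ be the next site. By (\ref{one}), the average of $P'_{ab}$ over $z_l$ is $P_{ab}+P_{al}P_{lb}/(1-P_{ll})$. This replaces $A$ by its Schur complement. Let $\Xi$ be the deviation of $P'$ from its average, extended by zero in row and column $l$. The new $H$ is then a restriction of $(A-\Xi_{KK})^{-1}$. With sums over $a,b\ne l$,
\[ \langle f,\Xi g\rangle=2\,{\rm Re}\Big(w\sum_{a,b}f_aS_{al}\overline{S_{ab}}S_{lb}g_b\Big)+(|w|^2-\E_{z_l}|w|^2)\sum_af_aP_{al}\sum_bP_{lb}g_b. \]
Over all sites, the rows and columns of $\Xi$ sum to zero, so we may subtract constants from $f$ and $g$. Since $\|S\|=1$,
\be\label{key} |\langle f,\Xi g\rangle|^2\le C\Big(\min_c\sum_{a\ne l}P_{al}(f_a-c)^2\Big)\Big(\min_c\sum_{b\ne l}P_{lb}(g_b-c)^2\Big). \ee
For $f\in\R^K$, the choice $c=0$ and (\ref{hardy}) bound the first factor by $C\mu\cE(f)$. The choice $c=f_l$ bounds its sum over $l$ by $2\cE(f)$. The second factor behaves in the same way. Hence $W=\cE^{-1/2}\Xi_{KK}\cE^{-1/2}$ satisfies
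\[ \E W=0,\qquad\|W\|\le C\mu,\qquad\E WW^T\le C\mu/k,\qquad\E W^TW\le C\mu/k. \]

Now
\be\label{incr} (A-\Xi_{KK})^{-1}-H=H\cE^{1/2}(W+W\Theta W)\cE^{1/2}H, \ee
where $\Theta=(\cE^{-1/2}A\cE^{-1/2}-W)^{-1}$. The symmetric part of $\Theta^{-1}$ is at least $1/2$, so $\|\Theta\|\le2$. By Cauchy--Schwarz, $\|\E W\Theta W\|\le C\mu/k$.

Give the initial space $\R^{K_0}$ the norm $|u|_0^2=\langle u,\Gamma_0u\rangle$. Regard (\ref{incr}) as a bilinear form on the subspace $\R^K$, and extend it by zero on the orthogonal complement. Since $\Gamma\le2(\Gamma_0)_{KK}$, it has norm at most $C\mu$, and its conditional mean and both second moments have norm at most $C\mu/k$. On vectors supported in the current set, these increments add up to $H-H_0$. Freedman's inequality gives
\be\label{siegel} |\langle u,(H-H_0)v\rangle|\le\varepsilon|u|_0|v|_0\quad(u,v\in\R^K),\qquad\varepsilon=\lambda^3\sqrt\mu. \ee
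In particular, $\Gamma\le2(\Gamma_0)_{KK}$ persists.

To obtain (i), put $\widehat H=(H_0)_{KK}$ and write $f=Hu=\widehat Hv$. Pairing $\widehat H(v-u)=(H-\widehat H)u$ with $v-u$ gives $|v-u|_0\le\varepsilon|u|_0$. Therefore
\[ \cE(f)=\langle u,Hu\rangle\ge(1-\varepsilon)|u|_0^2\ge(1-3\varepsilon)|v|_0^2=(1-3\varepsilon)\cE_0(H_0v). \]
The function $H_0v$ extends $f$ to $K_0$. This proves (i), with room to spare.

\emph{The rows.} Fix an open $a\in K$. Let $x_b=S_{ab}$ if $b\ne a$ is a site of $J$ not yet closed, and $x_b=0$ otherwise. Put $u_b=|x_b|^2$ and $r=\sum_bu_b^2$. We follow $r$ until $a$ is closed, counting no increment in that last step. Closing $l$ deletes $x_l$ and adds $x_lwS_{lb}$ to each remaining coordinate. Expanding the fourth powers,
\[ k\,\E\Delta r\le-r+5\langle u,Pu\rangle+C\mu^{3/2}\le-r/2+C\mu^{3/2}. \]
Here the cubic and quartic terms are bounded using $|x_b|,|S_{lb}|\le\sqrt\mu$ and $\sum_{l,b}u_lP_{lb}\le1$. The second inequality is (\ref{small}).

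Let $S^\circ$ be the off-diagonal part of $S$, which has norm at most $2$. Let $\xi_b=u_b\overline{x_b}$, so that $\|\xi\|\le\mu$. Then
\[ |\Delta r|\le C|x_l||(S^\circ\xi)_l|+C\mu u_l. \]
The sum over $l$ of the squares of these bounds is at most $C\mu^3$. Initially $r\le m$. Solving the recursion, and applying Freedman's inequality to the weighted noise for each $k\ge1$, we find
\be\label{four} r\le Cm\sqrt{k/k_0}+\lambda^3\mu^{3/2}\le Cm\sqrt{k/k_0}+m^{1.4}. \ee
The same argument applies to columns.

\emph{The entries.} While $a$ and $b$ are open, $S_{ab}$ is a martingale with increments at most $2\mu$. Its conditional variance is at most $2Y/k$, where $Y=\sum_lP_{al}P_{lb}$ and $l\ne a,b$ runs over the sites of $J$ not yet closed. By (\ref{four}) and Cauchy--Schwarz, $Y\le Cm$. This gives (ii) at every time, so the off-diagonal entries stay below $\mu$. Stopping is now excluded.

\emph{Distant entries.} Put $\varphi_{ab}=\min(1,2m|a-b|/R)$ and $\tau_a=\sum_bu_b\varphi_{ab}$. Under the hypothesis of (iii), initially $\tau_a\le3m$. The triangle inequality for $\varphi$ gives $k\,\E\Delta\tau_a\le2\max_l\tau_l$. Also
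\[ |\Delta\tau_a|\le C|x_l|\big(|x_l|+|(S^\circ\xi)_l|\big),\qquad\xi_b=\varphi_{ab}\overline{x_b}, \]
and the squares of these bounds sum to at most $C\mu$. Freedman's and Gronwall's inequalities give $\max_a\tau_a\le C(k_0/k)^2\lambda^6\sqrt m$. For $k\ge k_0m^{1/10}$ this is at most $m^{0.29}$, and likewise for columns.

If $|a-b|\ge R/m$, every $l$ has $\varphi_{al}=1$ or $\varphi_{lb}=1$. So $Y\le2\mu m^{0.29}$ for these $k$. For smaller $k$, (\ref{four}) gives $Y\le Cm^{1.05}$. Thus $Y\le Cm^{1.05}$ throughout, and the total change of $S_{ab}$ has squared modulus at most $\lambda^5m^{1.05}\le m^{1.045}$. Since initially $P_{ab}\le m^2$, this proves (iii). \hfill$\square$

\subsection{Absence of narrow resonances}

Give the sites independent uniform labels in $[0,1]$, independent of the phases. Let $M(\sigma)$ be the set of sites $a$ whose label is the smallest in $B(a,\sigma)$. These sets decrease with $\sigma$. Distinct points of $M(\sigma)$ are more than $\sigma$ apart, and each site belongs to it with probability $\theta=(2\sigma+1)^{-d}$.

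\medskip
{\bf Lemma 2} \emph{Let $(S,K)$ be as in Lemma 1, let $\sigma\ge\lambda$, and let $J=K\setminus M(\sigma)$. With probability at least $1-5|K|e^{-\lambda}$,}
\[ \|(Z_J^{-1}-S_{JJ})^{-1}\|\le\sigma^{11d}. \]

\emph{Proof.} Put $T=Z_KS_{KK}$, $\gamma=\theta^5$ and $Q=(1-(1-\gamma)T)^{-1}$. Let $g_a(z)$ be the $aa$ entry of $S^{K\setminus\{a\}}$, as a function of the phases. Then
\[ Q_{aa}^{-1}=1-(1-\gamma)z_a\,g_a((1-\gamma)z). \]
Always $|g_a|\le1$. By Lemma 1(ii), $|g_a|\le1/2$ on the torus outside a set of measure $e^{-\lambda}$. The value $g_a((1-\gamma)z)$ is the Poisson integral of these boundary values. By Markov's inequality its modulus is at most $3/4$ outside probability $4e^{-\lambda}$. Fix phases for which this holds for all $a$, so that $|Q_{aa}|\le4$.

Since ${\rm Re}\,Q^{-1}\ge\gamma$, we have $\gamma QQ^*\le{\rm Re}\,Q$. The positive matrices $F_a=\gamma^2Q^*1_{\{a\}}Q$ therefore satisfy $\|F_a\|\le4\gamma$ and $\sum_aF_a\le1$. Consider
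\[ F=\sum_{a\in K}(1_{M(\sigma)}(a)-\theta)F_a. \]
Within each of the $1/\theta$ residue classes modulo $2\sigma+1$, the summands are independent. Outside probability $|K|e^{-5\lambda}$, Freedman's inequality gives $\|F\|\le C\lambda\theta^{-1}\sqrt\gamma<\theta/4$.

Suppose a unit vector $\psi$ supported in $J$ had $\|\psi-1_JT\psi\|\le\gamma^2/9$. By (\ref{quasi}), $\phi=\gamma^{-1}Q^{-1}\psi$ would have norm at most $2$. But $\langle\phi,F\phi\rangle=-\theta$, a contradiction. The inverse in the lemma thus has norm at most $9\gamma^{-2}\le\sigma^{11d}$. \hfill$\square$

\subsection{Perturbations of small rank}

{\bf Lemma 3} \emph{Let $\rho$ be large. Let $K$ be a finite set of open sites with $|S_{aa}|\le1/4$ and $|S_{ab}|\le\rho^{-50}$ for distinct $a,b\in K$.}
\begin{itemize}
\item[(i)] \emph{If $D\subset K$ and $|D|\le\rho^{30}$, then for any phases the rows and columns of $S^D-S$ at $K\setminus D$ have norm at most $3\rho^{-35}$.}
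\item[(ii)] \emph{Let $\widetilde S$ be another scattering matrix in which $K$ is open, with ${\rm rank}(\widetilde S-S)\le\rho$. There is a rule that successively selects sites of $K$, looking only at the phases of sites already selected, and stops at a set $D$ with $|D|\le2\rho^{22}$. With probability at least $1-2^{-\rho}$, the rows and columns of $\widetilde S^D-S$ at $K\setminus D$ have norm at most $\rho^{-6}$.}
\end{itemize}

\emph{Proof.} In (i), $\|S_{DD}\|\le1/4+\rho^{-20}$, so $\|(Z_D^{-1}-S_{DD})^{-1}\|\le2$. Also $\|S_{aD}\|,\|S_{Da}\|\le\rho^{-35}$ for $a\in K\setminus D$. Now (\ref{close}) proves (i). It also shows that the entries within $K\setminus D$ change by at most $2\rho^{-70}$.

For (ii) we proceed in rounds. Write $\widetilde S-S=\Phi B\Psi$, where $\Phi$ and $\Psi^*$ are isometries with at most $\rho$ columns and $\|B\|\le2$. Let $I$ be the set of open $a\in K$ at which the row of $\Phi$ and the column of $\Psi$ have total squared norm greater than $\rho^{-20}$. Then $|I|\le2\rho^{21}$.

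Close $I$ in both matrices. On the remaining open sites, the resolvent identity gives $\widetilde S^I-S^I=\Phi'B'\Psi'$, with
\[ \Phi'=\Phi+S_{\cdot I}(Z_I^{-1}-S_{II})^{-1}\Phi_I,\qquad\Psi'=\Psi+\Psi_I(Z_I^{-1}-S_{II})^{-1}S_{I\cdot}, \]
\[ B'=B+B\Psi_I(Z_I^{-1}-\widetilde S_{II})^{-1}\Phi_IB. \]
The rank is still at most $\rho$. As in (i), $\|\Phi'\|,\|\Psi'\|\le3$, and at the remaining sites of $K$ the rows of $\Phi'$ and the columns of $\Psi'$ have norm at most $2\rho^{-10}$. Applying (\ref{weak}) to at most $\rho^2$ entries gives $\|B'\|\le C\rho^3$ with conditional probability at least $1/2$. In that case the rows and columns of the new difference at these sites have norm at most $C\rho^{-7}\le\rho^{-6}/2$.

Stop when the last bound holds, and otherwise repeat with the new matrices, for at most $\rho$ rounds. At most $2\rho^{22}$ sites are closed, so the estimates from (i) apply in every round. All rounds fail with probability at most $2^{-\rho}$. Combining the bound on $\widetilde S^D-S^D$ with (i) finishes the proof. \hfill$\square$

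\section{The infinite network}

\subsection{Scales}

Fix $\kappa$ large in terms of $d$, and then take $N$ large. Define
\[ y_{-1}=\tfrac15\log N,\qquad y_{j+1}=y_j^\kappa,\qquad L_j=e^{y_j},\qquad R_j=e^{\sqrt{y_j}}, \]
\[ m_j=1/L_{j-1},\qquad q_j=\sum_{0\le i<j}m_i^{1/4}\le1.1\,N^{-1/20}. \]

We will construct random sets $\Z^d=K_0\supset K_1\supset\cdots$, using a new independent family of labels in each step. Given a site $x$, put $X=B(x,L_j)\setminus K_j$ and $K=K_j\cap B(x,L_j/2)$. Call $x$ \emph{$j$-good} if the following hold, and \emph{$j$-bad} otherwise.
\begin{itemize}
\item[(a)] Every $a\in B(x,L_j/2)$ is within distance $R_j$ of $K_j$. The row and column of $G_X$ at every such $a$ have norm at most $1/L_{j+5}$ outside $B(a,R_j)$.
\item[(b)] $(S_X,K)$ is $(q_j,m_j)$-conducting.
\item[(c)] Every $f\in\R^K$ agrees on $K$ with a finitely supported $F:\Z^d\to\R$ such that $\|\nabla F\|^2\le R_j\,\cE(f)$.
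\end{itemize}
Let $\F_j$ be generated by $V$, the sets $K_0,\dots,K_j$, the labels used to construct them, and the phases outside $K_j$. Goodness at scale $j$ is $\F_j$-measurable.

\medskip
{\bf Proposition 4} \emph{The sets $K_j$ can be constructed so that, for every $j$:}
\begin{itemize}
\item[(1)] \emph{given $\F_j$, the phases in $K_j$ are independent and uniform;}
\item[(2)] \emph{whether $a\in K_j$ depends only on the vertex matrices, phases and labels within distance $L_j$ of $a$;}
\item[(3)] \emph{every site is $j$-bad with probability at most $1/L_{j+2}$.}
\end{itemize}
The proof, by induction, occupies the next five subsections.

\subsection{The first scale}

For $j=0$ we have $G_X=S_X=V$, so (a) holds. With probability at least $1-1/L_2$, all vertex matrices involving $B(x,L_0)$ are flat. Assume this, and let $f\in\R^K$. Let $\beta_v$ be the mean of $f$ over the channels leaving $v$. Splitting the incoming and outgoing values into constant and mean-zero parts, flatness gives
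\be\label{init} 8\,\cE(f)\ge\sum_v\ \sum_{a\text{ entering or leaving }v}(f_a-\beta_v)^2. \ee
Hence $\|\nabla\beta\|^2\le C\cE(f)/n$ and $\|\nabla f\|^2\le C\cE(f)$. The latter is (c).

By the Sobolev inequality, $\max\beta_v^2\le C\cE(f)/n$. With (\ref{init}) and duality, this gives $\langle u,\cE^{-1}u\rangle\le C(\|u\|^2+\|u\|_1^2/n)$. The matrix $Q=1-\cE$ has nonnegative entries at most $N^{-1/2}$ and row sums at most one. From $\cE^{-1}=1+Q+Q\cE^{-1}Q$ we obtain
\[ \langle u,\cE^{-1}u\rangle\le\|u\|^2+CN^{-1/2}\|u\|_1^2. \]
Since $m_0=N^{-1/5}$, this proves (b).

\subsection{Construction of the next set}

Fix $j$. We write $L,R,m,q$ for the parameters at scale $j$, and good and bad refer to this scale. Put
\[ \lambda=y_{j+4},\qquad\rho=L^{d+2},\qquad\mu_t=(2m)^{1.04^t},\qquad\sigma_1=L,\qquad\sigma_{t+1}=\sigma_t^{31d}. \]
Let $t_*$ be the first $t$ with $\mu_t\le\rho^{-100}$, and set $\sigma_*=\sigma_{t_*}$ and $h=\sigma_*^{31d}$. Since $t_*\le C\log y_j$, we have $\log h\le y_j^C$ with $C$ independent of $\kappa$. Our choices therefore ensure
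\be\label{sizes} h^{10}\le R_{j+1},\qquad2m\le\lambda^{-1000},\qquad2\sigma_t^{-1/6}\le\mu_t^2\quad(t\ge1),\qquad\sigma_*\ge\rho^{100}. \ee

For a finite set $\Omega$, define
\[ K(\Omega)=\{a\in K_j:\ a\text{ is good and }B(a,L)\subset\Omega\}, \]
\[ X_0(\Omega)=\Omega\setminus K_j,\qquad X_t(\Omega)=X_0(\Omega)\cup\big(K(\Omega)\setminus M(\sigma_t)\big). \]
Write $X_*(\Omega)=X_{t_*}(\Omega)$ and $K_*(\Omega)=K(\Omega)\cap M(\sigma_*)$. In these auxiliary systems, the bad sites of $K_j$ remain open.

To construct $K_{j+1}$, first keep only the good sites of $K_j\cap M(\sigma_*)$, and reveal the other phases. Next, call a connected component of $\bigcup_{b\text{ bad}}B(b,3h)$ a \emph{cluster}. For each cluster $\Omega$ with at most $L^{d+1}$ bad sites, consider $S=S_{X_*(\Omega)}$. Let $\widetilde S$ be obtained from it by closing the bad sites of $K_j\cap\Omega$; the difference has rank at most $\rho$. If Lemma 3 applies with $K=K_*(\Omega)$, run its rule and \emph{delete} the selected sites. The sites that remain form $K_{j+1}$.

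Property (1) holds because no decision uses the phase of a site that is still kept. Property (2) holds because the clusters on which we act have diameter at most $h\rho$. It remains to bound the probability that a given site $x$ is $(j+1)$-bad.

Call an event \emph{likely} if it fails with probability at most $L_{j+1}^Ce^{-\lambda}$, which is less than $1/L_{j+3}$. Call a quantity \emph{negligible} if it is at most $e^{C\lambda}/L_{j+5}$.

The bound (\ref{weg}) on $B(x,2L_{j+1})$ is likely. It is also likely that this ball has at most $L^{d+1}$ bad sites. Otherwise it contains $cL$ bad sites more than $5L$ apart. Their events are independent by (2), so the probability is at most $(CL_{j+1}^d/L_{j+2})^{cL}$. We assume both likely events.

Let $\Lambda=B(x,L_{j+1})$. In the next two subsections, $\Omega$ is either $\Lambda$ or one of the at most $\rho$ clusters meeting it. All of these lie in $B(x,2L_{j+1})$. We never condition on (\ref{weg}). We use it only to deduce the hypotheses of Lemmas 1--3, which are events determined by the data already revealed.

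\subsection{Gluing good boxes}

Let $S=S_{X_0(\Omega)}$ and $K=K(\Omega)$. By the comparison principle, (a)--(c) hold for this system around every $a\in K$, up to negligible errors. The errors are also negligible relative to the local Dirichlet forms, since (\ref{cond}) bounds these below by $L^{-2d}$.

\medskip
{\bf Lemma 5} \emph{Every $f\in\R^K$ agrees on $K$ with a finitely supported $F$ satisfying $\|\nabla F\|^2\le R^C\cE(f)$. The pair $(S,K)$ is $(q+m,2m)$-conducting, and}
\be\label{decay} 0\le\cE^{-1}(a,b)\le|a-b|^{-1/6}\qquad(a,b\in K,\ |a-b|\ge L). \ee

\emph{Proof.} Fix $a\in K$ and let $s=R^{C_1}$, with $C_1$ large in terms of $d$. Then $s<L/4$. Join $b,c\in K_j\cap B(a,s)$ if $P_{bc}+P_{cb}\ge s^{-3d}$. We claim that $K_j\cap B(a,3R)$ lies in one component of this graph.

Let $A$ be a component meeting $B(a,3R)$. Let $3R\le\ell\le t\le3s/4$, and let $\chi:\Z^d\to[0,1]$ be $1/\ell$-Lipschitz and supported in $B(a,t)$. In (\ref{form}) for $\chi1_A$, pairs more than $R$ apart contribute negligibly, and the other pairs leaving $A$ contribute at most $Cs^{-d}$. Pairs within $A$ are controlled by the Lipschitz bound. By (c), $\chi1_A$ agrees on $K_j\cap B(a,s)$ with a function $F$ such that
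\be\label{cut} \|\nabla F\|^2\le CR^3\ell^{-2}|A\cap B(a,t)|. \ee
Take $\ell=s/(4k)$ and $v_i=|A\cap B(a,i\ell)|$. The Sobolev inequality and (\ref{cut}) give
\[ v_1\ge1,\qquad v_{i+1}\ge c\ell^2R^{-3}v_i^{1-2/d}\quad(i<k). \]
Choosing first $k$ and then $C_1$ large, we get $|A\cap B(a,s/4)|\ge s^{d-1/2}$.

Suppose there were two such components. Let $\pi(b)$ be a nearest point of $K_j$ to $b$. In $B(a,s/4)$, both $\{b:\pi(b)\in A\}$ and its complement have at least $s^{d-1/2}$ points. By the isoperimetric inequality in a cube, at least $cs^{d-3/2}$ lattice edges separate them. Take $\chi=1$ on $B(a,s/2)$, with $\ell=s/4$ and $t=3s/4$. By (a), each separating edge yields two sites, at most $2R+1$ apart, where $F$ takes the values $1$ and $0$. Joining them by lattice paths gives $\|\nabla F\|^2\ge cR^{-d-1}s^{d-3/2}$. This contradicts the bound $CR^3s^{d-2}$ from (\ref{cut}) when $C_1$ is large. The claim follows.

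For $f\in\R^K$, set $F(b)=f(\pi(b))$ if $b$ is within $R$ of $K_j$, and $F(b)=0$ otherwise. By (a), every nonzero difference of $F$ across an edge has the form $\pm(f_a-f_b)$, with $a\in K$ within $R+1$ of the edge and $b\in K_j\cap B(a,3R)$. By the claim, its square is at most $Cs^{4d}$ times the part of (\ref{form}) inside $B(a,s)$. Summing proves the first assertion.

The Sobolev inequality and Varopoulos' theorem now give, for $T\ge1$,
\be\label{heat} 0\le\cE^{-1}(a,b)\le\int_0^Te^{-t\cE}(a,b)\,dt+R^CT^{-1/2}. \ee
The semigroup describes a symmetric killed walk with jump rate at most one. Its jumps longer than $R$ have negligible rate. For $T\le L_{j+1}$, the probability that it covers a distance $r$ before time $T$ is thus at most $TR/r$ plus a negligible term. Taking $T=|a-b|^{2/5}$ gives $\cE^{-1}(a,b)\le R^C|a-b|^{-1/5}$, and hence (\ref{decay}).

Finally, take $T=L^{2/5}$ and partition $\Z^d$ into cubes of side $L/2$, with a uniformly random shift. The walk leaves its initial cube before time $T$ with probability at most $CTR/L$. Averaged over the shift, such paths contribute to the integral in (\ref{heat}) a symmetric matrix with row sums at most $CT^2R/L$. The other paths contribute at most the inverses of the restrictions of $\cE$ to the cubes, and these obey (\ref{cond}) by (b). Since all entries are nonnegative, we may assume $u\ge0$, and we obtain
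\[ \langle u,\cE^{-1}u\rangle\le(1+q+L^{-1/6})\|u\|^2+(m^2+L^{-1/6})\|u\|_1^2. \]
The bound $P_{ab}\le2m$ follows from (a) and (b). \hfill$\square$

\subsection{Thinning}

Apply Lemma 2 to $(S,K)$ with each $\sigma_t$, $1\le t\le t_*$. It is likely that $T=Z_J^{-1}-S_{JJ}$, with $J=K\setminus M(\sigma_t)$, satisfies $\|T^{-1}\|\le\sigma_t^{11d}$. In the series
\[ T^{-1}=\frac14\sum_{i\ge0}(1-T^*T/4)^iT^*, \]
the terms with $i>\sigma_t^{23d}$ then have negligible sum. Up to a negligible error, $T$ has range $R$. By (\ref{close}), we obtain the following.

\medskip\noindent
\emph{Locality.} If $b$ is good and $B(b,L)\subset\Omega$, the row and column of $G_{X_t(\Omega)}$ at $b$ are negligible outside $B(b,\sigma_t^{30d})$.
\medskip

Now fix the labels, and apply Lemma 1 successively to pass from $X_{t-1}(\Omega)$ to $X_t(\Omega)$. We claim it is likely that, for every $1\le t\le t_*$, the system $X_t(\Omega)$ on $K\cap M(\sigma_t)$ is $(q+Cm^{1/3},\mu_t)$-conducting, and that its form satisfies
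\be\label{trace} \cE_t^{-1}\le\prod_{0\le i<t}(1+\mu_i^{1/3})\;\cE^{-1}\big|_{K\cap M(\sigma_t)}. \ee
Indeed, (\ref{trace}) follows inductively from Lemma 1(i). Its right side is controlled by the diagonal bound of Lemma 5 and the off-diagonal bound $\sigma_t^{-1/6}$ from (\ref{decay}). With (\ref{sizes}), this gives (\ref{cond}). The entry bound $\mu_t$ follows from Lemma 1(iii) and locality, because $\sigma_1\ge R/\mu_0$ and $\sigma_{t+1}\ge\sigma_t^{30d}/\mu_t$.

In particular, Lemma 3 applies to $S_{X_*(\Omega)}$ and $K_*(\Omega)$. It is likely that its rule succeeds in every cluster meeting $\Lambda$.

\subsection{The next scale}

We verify (a)--(c) at $x$ for $X=\Lambda\setminus K_{j+1}$. Write $X_*=X_*(\Lambda)$. Let $\mathcal X$ be the set of bad or deleted sites in $\Lambda$, so that $|\mathcal X|\le\rho^{24}$. The sets $X$ and $X_*\cup\mathcal X$ agree except within distance $L$ of the boundary of $\Lambda$.

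\emph{Property (a).} Fix $a\in B(x,L_{j+1}/2)$. There are few bad sites, so by (a) at scale $j$ the ball $B(a,R_{j+1})$ contains $\sigma_*^{2d}$ good sites of $K_j$ that are more than $2\sigma_*$ apart. These belong to $M(\sigma_*)$ independently, each with probability at least $(3\sigma_*)^{-d}$. It is likely that more than $\rho^{24}$ of them do, for every $a$. Then one of them lies in $K_{j+1}$.

For the decay, put $r=\sigma_*^{30d}$ and $k=y_{j+7}$. Suppose $b\in B(x,3L_{j+1}/4)$ is farther than $r$ from $\mathcal X$. By locality and the comparison principle, column $b$ of $G_{X\cap B(b,r)}$ is negligible outside $B(b,r)$. It vanishes outside $B(b,2r)$. Hence (\ref{res}) gives
\be\label{iterate} |G_X(a,b)|\le e^{-1}\max_{|c-b|\le2r}|G_X(a,c)|\qquad\text{if }|a-b|>2r. \ee
Choose $t\in[h/2,h]$ such that $\big||c-a|-t\big|>10kr$ for all $c\in\mathcal X$. This is possible because $h>100kr\rho^{24}$. Iterating (\ref{iterate}) $k$ times gives $|G_X(a,b)|\le e^{3\lambda-k}$ whenever $\big||b-a|-t\big|\le r$. For any $b$ outside $B(a,t)$, identity (\ref{res}) reads
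\[ G_X(a,b)=\sum_{c\in X\cap B(a,t)}G_X(a,c)\,z_c\,G_{X\setminus B(a,t)}(c,b), \]
and only sites with $|c-a|\ge t-2N$ contribute. So row $a$ of $G_X$ has norm at most $e^{C\lambda-k}\le1/L_{j+6}$ outside $B(a,h)$. Columns are treated in the same way. This proves (a), with the smaller radius $h$ for the decay.

\emph{Properties (b) and (c).} Let $a\in K_{j+1}\cap B(x,L_{j+1}/2)$. We compare the rows of $S_X$ and $S_{X_*}$ at $a$. By the decay just proved, each is determined, up to a negligible error, by its closed sites in $B(a,h)$.

If $a$ is within $h$ of a bad site, then $B(a,2h)$ lies in a cluster $\Omega$. On $B(a,h)$, our two systems agree with the systems $\widetilde S^D$ and $S$ of that cluster, and Lemma 3(ii) applies. Otherwise $X$ differs from $X_*$ on $B(a,h)$ only by deleted sites, and Lemma 3(i) applies. In both cases the rows differ by at most $2\rho^{-6}$, and so do the columns.

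Let $p_a$ be the sum of the squared norms of these two differences. Then $\max p_a\le8\rho^{-12}$. Up to negligible errors, the differences are rows and columns of $S_{X_*\cup\mathcal X}-S_{X_*}$. This operator has norm at most $2$ and rank at most $3\rho^{24}$, so $\sum_ap_a\le C\rho^{24}$.

Let $\cE_*$ and $\cE_X$ be the forms of $S_{X_*}$ and $S_X$. For $f$ supported on $K_{j+1}\cap B(x,L_{j+1}/2)$, inequality (\ref{hardy}) gives
\[ \|[S_X-S_{X_*},f]\|_{\rm HS}^2\le2\sum_ap_af_a^2\le C\rho^{-12}\cE_*(f). \]
By (\ref{form}), it follows that $\cE_X(f)\ge(1-C\rho^{-6})\cE_*(f)$. The off-diagonal entries of $P$ on this set are at most $C\rho^{-12}\le m_{j+1}$. Since $q_{j+1}=q+m^{1/4}$, property (b) follows from Section 4.5.

Finally, (\ref{trace}) provides an extension of $f$ to $K(\Lambda)$ with energy at most $2\cE_*(f)$ in the system $X_0(\Lambda)$. Lemma 5 extends it further to a function $F$ with $\|\nabla F\|^2\le4R^C\cE_X(f)\le R_{j+1}\cE_X(f)$. This is (c), and Proposition 4 is proved.

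\subsection{The return probability}

Fix a site $a$. Let $M_i$ be the set $M(\sigma_*)$ used to construct $K_{i+1}$, and let $E_j$ be the event that $a\in M_i$ for all $i<j$. It depends only on the labels, and $\Prob(E_j)\ge1/L_j$.

Suppose $E_j$ holds and, for each $i\le j$, the ball $B(a,L_{i+1})$ has no $i$-bad site. Then $a\in K_j$ and $a$ is $j$-good. Goodness at scale $i$ is independent of the later labels. Conditionally on $E_j$, this supposition therefore fails with probability at most
\[ \sum_{i\ge0}CL_iL_{i+1}^d/L_{i+2}\le1/N. \]

Let $g_r=G_{B(a,r)\setminus\{a\}}(a,a)$, so that $|g_r|\le1$. By Proposition 4(1) and the averaging property of Section 2.1,
\[ \E[g_{L_j}\mid\F_j]=G_{B(a,L_j)\setminus(K_j\cup\{a\})}(a,a). \]
If $a\in K_j$ is $j$-good, the squared modulus of this quantity is at most $q_j+m_j^2$.

Fix $r$ and take $j$ large. On $E_j$, no site of $B(a,r)\setminus\{a\}$ belongs to $K_j$, so $\F_j$ reveals the phases there. Conditioning on $E_j$ does not change the law of $(V,Z)$. Also, $g_r$ is the conditional expectation of $g_{L_j}$ given $V$ and the phases in $B(a,r)\setminus\{a\}$. Jensen's inequality gives
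\[ \E|g_r|^2\le\E\big[\,|\E[g_{L_j}\mid\F_j]|^2\,\big|\,E_j\big]\le q_j+m_j^2+1/N\le2N^{-1/20}. \]

The contributions to $g_r$ from paths of different lengths have different degrees in the phases, so they are orthogonal. For $2Nt\le r$, the contribution of length $t$ is $\overline{z_a}c_t$. Letting $r\to\infty$ proves Theorem 1.

\subsection{The spectrum}

For $|\zeta|<1$, put
\[ f_a(\zeta)=\langle\delta_a,V(1-\zeta\Pi ZV)^{-1}\delta_a\rangle=\overline{z_a}\sum_{t\ge1}c_t\zeta^{t-1}. \]
This function is bounded by one and does not depend on $z_a$. Decomposing paths at their returns to $a$,
\[ \langle\delta_a,(1+\zeta U)(1-\zeta U)^{-1}\delta_a\rangle=\frac{1+\zeta z_af_a(\zeta)}{1-\zeta z_af_a(\zeta)}. \]
The absolutely continuous part of the spectral measure of $\delta_a$ thus has density
\be\label{dens} \frac{1-|f_a(\zeta)|^2}{|1-\zeta z_af_a(\zeta)|^2} \ee
at $\overline\zeta$, with respect to normalized arc length. The average of (\ref{dens}) over $z_a$ is the indicator of $|f_a(\zeta)|<1$.

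The law of $Z$ is invariant under a common rotation. So the radial limit $f_a(\zeta)$ exists almost surely at each fixed point of the circle, and its law does not depend on the point. The expected absolutely continuous mass is therefore $\Prob(|f_a(1)|<1)$. It is positive, because $\E|f_a(1)|^2=\mathcal R<1$.

We show that the event $|f_a(1)|<1$ is, up to null sets, the same for all $a$. For $b\ne a$, define the $2\times2$ contraction $F(\zeta)$ in the same way as $f_a$, with both $a$ and $b$ open. It depends on neither $z_a$ nor $z_b$.

The function $F_{ba}$ is almost surely not identically zero. Indeed, the shortest paths from $a$ to $b$ have nonzero amplitudes and carry distinct monomials in the phases. A nonzero bounded analytic function has nonzero boundary values almost everywhere. By rotation invariance, $F=F(1)$ satisfies $F_{ba}\ne0$ almost surely, and then $|F_{bb}|<1$.

By (\ref{one}), $|f_a(1)|=1$ exactly when $F$ preserves the norm of the vector
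\[ \big(1,\ z_bF_{ba}/(1-z_bF_{bb})\big). \]
Two different values of $z_b$ give linearly independent vectors, and the vectors whose norm a contraction preserves form a subspace. Hence, almost surely, $|f_a(1)|=1$ if and only if $F$ is unitary. This condition is symmetric in $a$ and $b$, as claimed.

The common event is invariant under translations of the network. By ergodicity its probability is zero or one, and we have seen that it is positive. The expected absolutely continuous mass of every $\delta_a$ is therefore one. So almost surely all these spectral measures are absolutely continuous, and (\ref{dens}) is positive almost everywhere. This proves Theorem 2.

\section*{Appendix - Haar matrices are flat}

Let $P$ be the matrix of squared moduli of a Haar matrix in $\U(N)$. An entry exceeds $N^{-1/2}$ with probability $(1-N^{-1/2})^{N-1}\le e^{-c\sqrt N}$.

For distinct columns $b,b'$, consider the overlap $\sum_a\min(P_{ab},P_{ab'})$. The variables $NP_{ab}$ and $NP_{ab'}$ have bounded second moments and converge jointly to independent standard exponentials. So the mean overlap tends to $1/2$. The overlap is a $4$-Lipschitz function of the unitary matrix in Hilbert--Schmidt norm. Such a function deviates from its mean by $t$ with probability at most $2e^{-cNt^2}$ \cite[Chapter 5]{Mec}.

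Outside probability $CN^2e^{-cN}$, all overlaps of columns and of rows are therefore at least $1/4$. Then $P$ and $P^T$ each contract the $\ell^1$ norm of vectors of sum zero by a factor $3/4$. The eigenvalues of $P^TP$ on these vectors are at most $9/16$. For large $N$, the matrix is thus flat with probability at least $1-\exp(-N^{1/4})$.

\end{document}
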